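\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Lm}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\gt}{g_{\rm top}}
\newcommand{\gz}{g_{\Z}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tr}{Tr}

\title{\large\bf HERMITIAN FORMS, SLICE GENUS\\ AND RATIONAL KNOTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
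\maketitle

\begin{abstract}
We determine the limit distribution of the Levine--Tristram signature function, the topological slice genus and the algebraic unknotting number among rational knots of $n$ crossings. In particular, the average topological slice genus is asymptotic to $\kappa\sqrt n$ for a constant $\kappa>1/\sqrt{2\pi}$. The previous upper bound had order $n/\log n$. The main step is an exact formula, valid for all knots: the $\Z$-slice genus equals its signature bound once that bound is large compared to the Nakanishi index. As a further application we obtain the topological slice genus of every torus knot.
\end{abstract}

\tableofcontents

\section{Introduction}

Once the knots of some class have been counted, one would like to know what a typical one looks like. For rational (2-bridge) knots the count is due to Ernst and Sumners \cite{ES}. Stoimenow \cite{St} refined it, finding generating functions for the rational knots of unknotting number one, and for those of given genus and signature. He deduced that at $n$ crossings the average genus is asymptotic to $n/4$, and the average absolute signature to $\sqrt{2n/\pi}$. The latter average was studied again in \cite{CLMR}. Genus and signature are now known to be asymptotically normal \cite{CDL,Ba}.

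The signature bounds the slice genus and the unknotting number from below, but the distribution of these two invariants has remained unclear. Baader, Kjuchukova, Lewark, Misev and Ray \cite{BKL} showed that the slice genus of a rational knot is on average negligible compared to its genus. Cohen, Lowrance, Madras and Raanes \cite{CLMR} bounded the average by $9.75\,n/\log n$. To our knowledge, the order of growth was not located more precisely than between $\sqrt n$ and $n/\log n$, in either the smooth or the topological category.

In this paper we settle the topological case. We extend Stoimenow's result from the signature to the whole Levine--Tristram signature function. Divided by $\sqrt n$, this function converges in the supremum norm to a Gaussian process $X$. For the topological slice genus $\gt$ and the algebraic unknotting number $u_a$ we then prove that, in distribution and in the mean,
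\[
\frac{\gt}{\sqrt n}\to\frac12\max|X|,\qquad
\frac{u_a}{\sqrt n}\to\frac12(\max X-\min X).
\]

Behind this is a statement about individual knots. If the Alexander module is cyclic, as it is for rational knots, and the maximal signature $\hat\sg$ is at least $14$, then $\gt$ is $\hat\sg/2$ or $\hat\sg/2+1$. It equals $\hat\sg/2$ if the Alexander polynomial has no multiple root on the unit circle. This also leads to $\gt=\hat\sg/2$ for all torus knots. That equality was suggested by Baader, Banfield and Lewark \cite{BBL}, who proved it for three strands.

Our method is to shrink a Hermitian presentation matrix of the Blanchfield pairing. The topological meaning of its size is known from Borodzik and Friedl \cite{BF1,BF2} and from Feller and Lewark \cite{FL}. The closest earlier results on the algebraic side concern other coefficients or unimodular forms. Over $\mathbb R[t^{\pm1}]$ the minimal size was found in \cite{BF3}. Over $\Q(t)$, Livingston \cite{Li} found the minimal rank of a Witt class modulo torsion. Very indefinite unimodular forms over $\Z[t^{\pm1}]$ were treated by Hambleton and Teichner \cite{HT}. To deal with the torsion we use a theorem of Suresh \cite{Su} in Galois cohomology.

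The results on individual knots are stated in \S\ref{S2}. They rest on a splitting theorem, proved in \S\ref{S3} and \S\ref{S4}. The limit of the signature function is obtained independently in \S\ref{S5}. The applications follow in \S\ref{S6}.

\subsection{Preliminaries and notations}

For a knot $K$ and $\om\in S^1$, let $\sg_K(\om)$ and $\eta_K(\om)$ be the Levine--Tristram signature and nullity. Both are $0$ at $\om=1$. Let $\Delta$ be the Alexander polynomial. The \emph{Nakanishi index} $m(K)$ is the least number of generators of the Alexander module. Put
\[
\hat\sg=\max_{\Delta(\om)\ne0}|\sg_K(\om)|,\quad
\nu_\pm=\max_{\om}\bigl(\eta_K(\om)\pm\sg_K(\om)\bigr),\quad
\tilde\sg=\max(\nu_+,\nu_-),\quad
\mu=\frac{\nu_++\nu_-}2 .
\]
The numbers $\hat\sg$ and $\nu_\pm$ are even.

The least genus of a locally flat oriented surface in $B^4$ bounding $K$ is $\gt(K)$. Requiring its complement to have fundamental group $\Z$ gives the \emph{$\Z$-slice genus} $\gz(K)$. One has $\hat\sg\le2\gt\le2\gz$; see \cite{Po}. The \emph{algebraic unknotting number} $u_a(K)$ is the least number of crossing changes leading to a knot with $\Delta=1$.

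Let $\Lm=\Z[t^{\pm1}]$, with $\bar t=t^{-1}$. Let $L=\Q(t)$, $x=t+t^{-1}$ and $F=\Q(x)$. A Hermitian matrix $A$ gives the form $h(v,w)=v^*Aw$. A nonzero vector $v$ is \emph{isotropic} if $h(v,v)=0$. A Hermitian matrix $A$ over $\Lm$ \emph{presents} $K$ if the pairing $(v,w)\mapsto v^*A^{-1}w\in L/\Lm$ on its cokernel is isometric to the Blanchfield pairing. Then $\det A=\pm\Delta$, and $A$ has corank at most $m(K)$ modulo every prime ideal. We use the following facts.

\begin{itemize}
\item[(P1)] Some $A$ with $\sign A(1)=0$ presents $K$. For every $A$ presenting $K$, the matrix $A(\om)$ has nullity $\eta_K(\om)$ and signature $\sg_K(\om)+\sign A(1)$, with a suitable sign convention \cite[\S2.2, Lemma 3.2]{BF1}.
\item[(P2)] $2\gz(K)$ is the least size of a matrix $A$ presenting $K$ with $\sign A(1)=0$ \cite[Theorem 1.1]{FL}.
\item[(P3)] $u_a(K)$ is the least size of a matrix $A$ presenting $K$ with $A(1)$ diagonalizable over $\Z$ \cite{BF1,BF2}.
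\end{itemize}

\section{Slice genus and algebraic unknotting number}\label{S2}

\begin{theorem}\label{main}
For every knot $K$, with $m=m(K)$,
\[
\tilde\sg\le2\gz\le\max(\tilde\sg,\,m+12,\,14),\qquad
\mu\le u_a\le\max(\mu,\,m+12,\,14)+1 .
\]
\end{theorem}

Since $m$ is a lower bound for both $2\gz$ and $u_a$, this determines both invariants of every knot up to a universal additive constant. The theorem follows from the next one.

\begin{theorem}\label{split}
Let $A$ be a Hermitian matrix over $\Lm$ of size $N\ge15$ with $\det A(1)=\pm1$. Assume that $A$ has rank at least $13$ modulo every prime ideal. Assume also that $A(\om)$ has both a positive and a negative eigenvalue for each $\om\in S^1$. Then there is a Hermitian matrix $A_1$ over $\Lm$ of size $N-2$, with an isometric pairing on its cokernel, such that $\sign A_1(1)=\sign A(1)$.
\end{theorem}

\begin{proof}[Proof of theorem \ref{main}]
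Let $A$ present $K$, with size $N$ and $\sign A(1)=e$. By (P1), $A(\om)$ has
\[
\tfrac12\bigl(N-\eta_K(\om)\pm(\sg_K(\om)+e)\bigr)
\]
positive and negative eigenvalues, respectively. Hence $N\ge\max(\nu_++e,\nu_--e)$, which gives both lower bounds. If this inequality is strict and $N>\max(m+12,14)$, theorem \ref{split} lowers $N$ by $2$ and preserves $e$.

Starting with $e=0$ and using (P2), we obtain the bound for $\gz$. For $u_a$, first add diagonal entries $\pm1$ to arrange $e=(\nu_--\nu_+)/2$. The reduction then gives $N\le\max(\mu,m+12,14)$. One more diagonal entry $\pm1$ makes $A(1)$ odd and indefinite, hence diagonalizable over $\Z$. Now apply (P3).
\end{proof}

\begin{corr}\label{cyc}
Let $K$ have cyclic Alexander module, for example let $K$ be rational. Then
\[
\hat\sg/2\le\gt\le\gz\le\max(\hat\sg/2+1,\,7).
\]
If $\tilde\sg\ge14$, then $\gz=\tilde\sg/2$. If moreover $\Delta$ has no multiple root on $S^1$, then $\gt=\gz=\hat\sg/2$.
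\end{corr}

\begin{proof}
At a root $\om\in S^1$ of $\Delta$ we have $\eta_K(\om)=1$. So each of the two nearby values of $\sg_K$ differs from $\sg_K(\om)$ by $1$, and $\tilde\sg\le\hat\sg+2$. At a simple root the small eigenvalue changes sign. Then both $\sg_K(\om)+1$ and $\sg_K(\om)-1$ occur nearby, and $|\sg_K(\om)|+1\le\hat\sg$. Now apply theorem \ref{main}.
\end{proof}

\section{Isotropic vectors over $\Q(t)$}\label{S3}

Let $\mathcal O\subset L$ be the ring of functions without poles on $S^1$. It is a principal ideal domain. Call $a\in F$ \emph{positive} if $a\in\mathcal O$ and $a>0$ on $S^1$.

\begin{lemma}\label{approx}
Let $A$ be Hermitian over $\mathcal O$. Assume that each $A(\om)$, $\om\in S^1$, has at least $p$ positive and $p'$ negative eigenvalues. Then there is a matrix $P$ over $\Q[t^{\pm1}]$ with
\[
P^*AP=\la a_1,\dots,a_p,-b_1,\dots,-b_{p'}\ra,\qquad a_i,\,b_j\text{ positive}.
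\]
\end{lemma}

\begin{proof}
Suppose $p>0$. The sets $\{w\in\mathbb C^N:w^*A(\om)w>0\}$ are nonempty and path connected. At $\om=\pm1$ they contain real vectors. Joining locally constant choices by paths gives a continuous choice $w(\om)$ on the upper half circle, real at both ends. Extend it by $w(\bar\om)=\overline{w(\om)}$.

The Fourier coefficients of $w$ are real, so $w$ can be approximated uniformly by vectors over $\Q[t^{\pm1}]$. For a close approximation $w$, the element $w^*Aw$ is positive. It is a unit of $\mathcal O$, so $\mathcal Ow$ splits off orthogonally. Continue in the complement, treat the negative eigenvalues likewise, and clear denominators by units of $\mathcal O$.
\end{proof}

We have $L=F(\sqrt\delta)$ with $\delta=x^2-4$. To a Hermitian form $\varphi=\la c_1,\dots,c_k\ra$ over $L$ belongs the quadratic form $q_\varphi=\la1,-\delta\ra\otimes\la c_1,\dots,c_k\ra$ over $F$. Write $I^jF$ for the powers of the fundamental ideal in the Witt ring, and $H^j$ for Galois cohomology with coefficients $\Z/2$. We need these published results.

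\begin{itemize}
\item[(Q1)] $\varphi$ is isotropic iff $q_\varphi$ is, and $\varphi\mapsto q_\varphi$ is injective on Witt groups (Jacobson; see \cite[Chapter 10]{Sc}).
\item[(Q2)] A quadratic form with signature zero in every ordering is torsion in the Witt ring (Pfister; see \cite{Sc}). The group $I^4F$ is torsion-free. This follows from Milnor's exact sequence for $\Q(x)$ \cite[\S5]{Mi}, since $I^3$ of a number field is torsion-free.
\item[(Q3)] There are multiplicative isomorphisms $e_j:I^j/I^{j+1}\to H^j$ \cite{OVV}. For $F(i)/F$ they take the Scharlau transfer to corestriction, and the sequence
\[
H^3(F(i))\xrightarrow{\rm cor}H^3(F)\xrightarrow{\cup(-1)}H^4(F)
\]
is exact; see \cite[\S40, \S99]{EKM}.
\item[(Q4)] For the function field of a curve over a totally imaginary number field, every element of $H^3$ is a symbol \cite[Theorem 1.1]{Su}.
\end{itemize}

Let $\mathcal J$ consist of the Witt classes of Hermitian forms of even dimension $k$ whose discriminant $(-1)^{k/2}\det$ is a norm from $L$. For $\varphi\in\mathcal J$ we have $q_\varphi\in I^3F$.

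In an ordering of $F$ with $\delta>0$, every $q_\varphi$ has signature zero. In an ordering with $\delta<0$, the elements we called positive are positive. So a diagonal form with equally many positive and negative entries is torsion. Further, (Q1) and (Q2) give the following in the Witt group:
\begin{equation}\label{tors}
d\varphi=\varphi\quad(\varphi\in\mathcal J,\ d\text{ positive}),\qquad
\varphi+\varphi=0\quad(\varphi\in\mathcal J\text{ torsion}).
\end{equation}
Indeed, $\la1,-d\ra\otimes q_\varphi$ and $\la1,1\ra\otimes q_\varphi$, respectively, are torsion elements of $I^4F$.

\begin{lemma}\label{six}
An anisotropic form $\varphi$ whose class is a torsion element of $\mathcal J$ has dimension at most $6$.
\end{lemma}

\begin{proof}
By \eqref{tors}, $e_3(q_\varphi)\cup(-1)=0$. By (Q3) and (Q4), $e_3(q_\varphi)={\rm cor}\,e_3(\pi)$ for a 3-fold Pfister form $\pi$ over $F(i)=\Q(i)(x)$.

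Let $\pi'$ be the transfer of $\pi$ by a nonzero linear map $F(i)\to F$ that kills $1$. It has dimension $16$. It is isotropic because $\pi$ represents $1$, and it is torsion because $\pi$ is. The class $q_\varphi-\pi'$ is torsion and lies in $I^4F$, so it vanishes. As $q_\varphi$ is anisotropic, $2\dim\varphi\le14$. Finally, $\dim\varphi$ is even.
\end{proof}

\begin{prop}\label{eight}
If $a_1,\dots,a_7,b$ are positive, then $\psi=\la a_1,\dots,a_7,-b\ra$ is isotropic over $L$.
\end{prop}

\begin{proof}
Put $d=a_1\cdots a_7b$, and let $\varphi$ be the sum of $\psi$, $\la1,d\ra$ and eight copies of $\la-1\ra$. Its discriminant is $d^2$, and it is a torsion element of $\mathcal J$. It is also a unimodular form over $\mathcal O$, with signature zero on $S^1$.

As long as the dimension exceeds $6$, lemma \ref{six} provides an isotropic vector, which we may take primitive over $\mathcal O$. It lies in a unimodular plane of signature zero, which splits off over $\mathcal O$. We thus reach dimension $6$. By lemma \ref{approx}, in the Witt group
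\[
\varphi=\la c_1,c_2,c_3,-d_1,-d_2,-d_3\ra,\qquad c_i,\,d_i\text{ positive}.
\]
The discriminant $c_1c_2c_3d_1d_2d_3$ is a norm. Multiplying by $c_1c_2c_3$ and using \eqref{tors}, we get $\varphi=\pi_1-\pi_2$, where
\[
\pi_1=\la1,c_1c_2,c_1c_3,c_2c_3\ra,\qquad \pi_2=\la1,d_1d_2,d_1d_3,d_2d_3\ra .
\]
Both forms lie in $\mathcal J$, and $\pi_2-4\la1\ra$ is torsion. So \eqref{tors} gives $\pi_2+\pi_2=8\la1\ra$ and $\pi_2=d\pi_2$. Therefore
\[
\psi+\la1,d\ra=8\la1\ra+\pi_1-\pi_2=\pi_1+d\pi_2 .
\]
The entries $1$ and $d$ occur on the right as well. After cancelling them, $\psi$ is Witt equivalent to a form of dimension $6$. Hence it is isotropic.
\end{proof}

From now on let $\Lm_0=\Lm[(1-t)^{-1}]$, a unique factorization domain.

\begin{prop}\label{field}
Under the assumptions of theorem \ref{split}, there is an isotropic $v\in\Lm_0^N$ such that the entries of $Av$ have no common prime factor.
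\end{prop}

\begin{proof}
Write $\Delta=\det A$ and $M=\Q[t^{\pm1}]^N$. We first rescale the form, so that it has seven positive eigenvalues everywhere.

Let $O_+$ and $O_-$ be the sets of $x=\om+\bar\om\in[-2,2]$ where $A(\om)$ has at least seven positive, respectively negative, eigenvalues. They are open in $[-2,2]$, and cover it because the rank is at least $13$. Cut $[-2,2]$ at rational interior points $c_j$, none a root of $\Delta$, into closed intervals lying alternately in $O_+$ and $O_-$. (There may be no cut.) Choose the sign of $f=\pm\prod(x-c_j)$ so that $f\ge0$ on the intervals of the first kind and $f\le0$ on the others.

Modulo $x-c_j$ we have a nondegenerate Hermitian form over an imaginary quadratic field. Its dimension is at least $15$, and both its indices are at least $7$. An indefinite form of dimension at least $3$ over such a field is isotropic, by Meyer's theorem applied to its trace form. So it contains seven orthogonal hyperbolic planes. Lift their standard bases to $e_{ji},e'_{ji}\in M$, $1\le i\le7$.

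Let $M'$ be generated by $M$ and all $e_{ji}/(x-c_j)$. The form $fh$ takes values in $\Q[t^{\pm1}]$ on $M'$. At $x=c_j$, its Gram matrix on the vectors $e_{ji}/(x-c_j)$ and $e'_{ji}$ is
\[
\begin{pmatrix}*&\gamma\,{\rm Id}_7\\ \gamma\,{\rm Id}_7&0\end{pmatrix},\qquad\gamma\ne0 .
\]
At the other points of $S^1$, the form $fh$ on $M'$ is congruent to $f(\om)A(\om)$. Thus it has everywhere at least seven positive eigenvalues and one negative eigenvalue. Lemma \ref{approx} gives an $N\times8$ matrix $P$, with columns in $M'$, such that $fP^*AP$ is invertible and of type $(7,1)$ on all of $S^1$.

Next we make $\det(P^*AP)$ prime to $\Delta$. There is a $P'$ with columns in $M$ such that $\det(P'^*AP')$ is prime to $\Delta$. To see this, use the Chinese remainder theorem and the fact that $A$ has rank at least $8$ modulo each prime $\fp\mid\Delta$. If $\fp=\bar\fp$, choose a nondegenerate subspace of dimension $8$. If $\fp\ne\bar\fp$, then $P'$ and $P'^*$ can be prescribed independently modulo $\fp$.

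For $P+\varepsilon P'$ the determinant is a polynomial in $\varepsilon$, whose leading coefficient is a unit at each $\fp\mid\Delta$. So for a suitable small rational $\varepsilon$ it is a unit at all these primes, and the type $(7,1)$ is retained. Replace $P$ by this matrix.

By lemma \ref{approx} and proposition \ref{eight}, there is an isotropic vector $v=Pa$ with $a\in L^8$. Scale it so that $v\in\Lm_0^N$ has no common prime factor in its entries. A prime element of $\Lm_0$ not dividing $\Delta$ cannot divide $Av$. A prime dividing $\Delta$ is not an integer, since $\Delta(1)=\pm1$, so it is one of the $\fp$ above. Locally at $\fp$, the matrices $P$ and $P^*$ are integral and $P^*AP$ is invertible. Hence $a=(P^*AP)^{-1}P^*Av$ is integral. If $\fp$ divided $Av$, it would divide $a$, and then $v$.
\end{proof}

\section{Splitting over the integers}\label{S4}

The entries of $Av$ may still vanish together at finitely many maximal ideals. We now remove these zeros.

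As in Trotter's work \cite{Tr}, it is convenient to use $s=(1-t)^{-1}$. It satisfies $\Tr s=s+\bar s=1$. The fixed ring of the involution on $\Lm_0$ is $R=\Z[(s\bar s)^{\pm1}]$, and $\Lm_0=R\oplus Rs$. All maximal ideals of $R$ have height two and finite residue field. For such an ideal $\fm$, a hat will denote $\fm$-adic completion. Put $q(w)=h(w,w)\in R$.

The first lemma is a variant of the ``coprime Schinzel hypothesis''; compare \cite{BDN}. \emph{Coprime} means having no common prime factor.

\begin{lemma}\label{coprime}
Let $D$ be $R$ or $\hat R$, and let $\fb\subset D$ be an ideal contained in no prime of height at most one. If $\phi_1,\phi_2\in D[y_1,\dots,y_k]$ are coprime, they take coprime values at some point with all coordinates in $\fb$.
\end{lemma}

\begin{proof}
It suffices to substitute for $y_k$, keeping the polynomials coprime in $D'=D[y_1,\dots,y_{k-1}]$. The ideal $(\phi_1,\phi_2)$ contains a nonzero $\rho\in D'$. Any common prime factor after substitution is one of the prime factors $\pi_i$ of $\rho$. Modulo each $\pi_i$, one of $\phi_1,\phi_2$ is a nonzero polynomial in $y_k$.

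The primes $\fp_i=\pi_iD'\cap D$ have height at most one. Choose maximal ideals $\fm_i\supset\fp_i$. By prime avoidance there is $\xi\in\fb\prod\fm_i$ outside all $\fp_i$. It is a nonzero nonunit in each $D/\fp_i$, so its powers are distinct there. A high power of $\xi$ is therefore not a root of any of the finitely many polynomials above.
\end{proof}

\begin{lemma}\label{local}
If a Hermitian form on a free $\hat\Lm_0$-module has rank at least $3$ modulo the maximal ideals, there are vectors $e,f$ with $q(e)=q(f)=0$ and $h(e,f)=1$.
\end{lemma}

\begin{proof}
Modulo its Jacobson radical, $\hat\Lm_0$ is one of the following: a finite field with nontrivial involution, a product of two exchanged finite fields, or a finite field of odd characteristic with trivial involution. In each case such a pair exists. Lift it so that $h(e,f)=1$. Then $q(e)\in\fm\hat R$, and Hensel's lemma solves
\[
q(e+\xi sf)=q(e)+\xi+\xi^2s\bar s\,q(f)=0,\qquad \xi\in\fm\hat R .
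\]
Replace $e$ by $e+\xi sf$, and rescale $f$ to restore $h(e,f)=1$. Then replace $f$ by $f-sq(f)e$.
\end{proof}

We call $e,f$ a \emph{hyperbolic pair}. Its span splits off, and the rank modulo the maximal ideals drops by $2$.

\begin{prop}\label{unimod}
Under the assumptions of theorem \ref{split}, there is an isotropic $w\in\Lm_0^N$ such that the entries of $Aw$ generate $\Lm_0$.
\end{prop}

\begin{proof}
Let $M=\Lm_0^N$, take $v$ from proposition \ref{field}, and let $U=v^\perp\subset M$. The ideal $I=h(v,M)$ lies in no prime of height one, so it has finite index. Let $\Sigma$ be the finite set of maximal ideals of $R$ containing $I\cap R$. Define
\[
\ell_1(w)=\Tr h(v,w),\quad \ell_2(w)=\Tr\bigl(s\,h(v,w)\bigr),\quad
\fa(w)=(\ell_1(w),\ell_2(w))=\Tr\bigl(\Lm_0h(v,w)\bigr).
\]
The $R$-linear forms $\ell_1,\ell_2$ are independent over $F$. Also $\ell_1(M)=\Tr I\supset I\cap R$, since $\Tr s=1$.

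Call $w$ \emph{good} at a maximal ideal $\fm$ of $R$ if
\begin{itemize}
\item[(i)] $q(w)\in\fa(w)R_\fm$, and
\item[(ii)] $Aw\notin\fn M+\Lm_0Av$ for each maximal ideal $\fn$ of $\Lm_0$ above $\fm$.
\end{itemize}
It suffices to find a $w$ that is good everywhere. Indeed, (i) then gives $q(w)=\Tr(\bar\theta\,h(v,w))$ for some $\theta\in\Lm_0$. So $w-\theta v$ is isotropic, and by (ii) the vector $A(w-\theta v)$ vanishes at no maximal ideal.

\medskip\noindent\emph{Step 1. The ideals $\fm\in\Sigma$.}
By lemma \ref{local}, $\hat M$ contains two orthogonal hyperbolic pairs $e_1,f_1$ and $e_2,f_2$. The vectors $Ae_1,Ae_2$ are independent modulo each $\fn$ above $\fm$. So at each such $\fn$, one of $e_1,e_2$ satisfies (ii). By the Chinese remainder theorem, a unimodular combination $e$ of them satisfies (ii) at all these $\fn$. Choose $f$ in the span of $f_1,f_2$ with $h(e,f)=s$.

Regard $q$ as a quadratic form over $\hat R$, with polar form $\Tr h$. Then $e,f$ span a hyperbolic plane over $\hat R$. Let $M^\circ$ be its orthogonal complement, a free $\hat R$-module of rank $2N-2$. On $M^\circ$ the form $q$ is nondegenerate over the fraction field. It is also nonzero modulo $\fm$, since $\Tr h$ has rank at least $4$ on $\hat M/\fm\hat M$. For $y\in M^\circ$ put
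\[
w(y)=e+y-q(y)f,\qquad \phi_i(y)=\ell_i(w(y))=\ell_i(e)+\ell_i(y)-q(y)\ell_i(f).
\]
Then $q(w(y))=0$.

The polynomials $\phi_1,\phi_2$ in the coordinates of $y$ are coprime. A prime of $\hat R$ dividing $\phi_1$ would divide all values of $\ell_1$, which is impossible. Over the fraction field they are not proportional. Each is constant or irreducible there, because a nondegenerate quadratic form in at least three variables is irreducible.

Lemma \ref{coprime} gives $y\in\fm M^\circ$ such that, for $w_\fm=w(y)$, the ideal $\fa(w_\fm)$ contains a power $\fm^j$. If $w\in M$ and $w\equiv w_\fm$ modulo $\fm^{j+1}$, then $\fa(w)\hat R=\fa(w_\fm)$ by Nakayama's lemma, and $q(w)\in\fm^{j+1}$. Also $w\equiv e$ modulo $\fm$. So $w$ is good at $\fm$.

\medskip\noindent\emph{Step 2. Fixing $\fa$.}
Take one $j$ for all $\fm\in\Sigma$, and choose $w_*\in M$ satisfying all the congruences of step 1. The affine polynomials $y\mapsto\ell_i(w_*+y)$ on the free $R$-module $M$ are coprime, by the properties of $\ell_1,\ell_2$ noted above. Apply lemma \ref{coprime} with $\fb=\prod_{\fm\in\Sigma}\fm^{j+1}$. We obtain a vector $w_0$, good on $\Sigma$, for which $\fa=\fa(w_0)$ has finite index in $R$.

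From now on we change $w_0$ only by elements of $U$. This leaves $\lambda=h(v,w_0)$ and $\fa$ unchanged. Let $\Sigma'$ be the finite set of maximal ideals containing $\fa$ that are not in $\Sigma$.

\medskip\noindent\emph{Step 3. The ideals $\fm\in\Sigma'$.}
Here $I\hat\Lm_0=\hat\Lm_0$, so there is $v'\in\hat M$ with $h(v,v')=1$. The span of $v,v'$ splits off, and its complement contains a hyperbolic pair $e,f$. The vector $w=\lambda v'+e$ lies in $w_0+\hat U$. It satisfies
\[
q(w)=\lambda\bar\lambda\,q(v')\in\fa\hat R,
\]
because $\lambda\bar\lambda=\Tr(s\bar\lambda\lambda)$. It also satisfies (ii), because $h(f,w)=1$ and $h(f,v)=0$.

Enlarge $j$ so that $\fm^j\subset\fa R_\fm$ for all $\fm\in\Sigma\cup\Sigma'$, and let $\fb'$ be the product of these $\fm^j$. The Chinese remainder theorem in $U$ gives $w_1\in w_0+U$ that is good on $\Sigma\cup\Sigma'$. Every element of $w_1+\fb'U$ is then good there as well. It satisfies (i) everywhere, since $\fa$ lies in no other maximal ideal.

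\medskip\noindent\emph{Step 4. Condition} (ii) \emph{elsewhere.}
We use the following case of the theorem of Eisenbud and Evans \cite[Theorem A]{EE}. Let $E$ be a finitely generated module over a Noetherian ring $D$ of finite dimension. Let $z\in E$, and let $E'\subset E$ be a submodule. Suppose that for every prime $\fp$, with residue field $k(\fp)$, the image of $Dz+E'$ spans a subspace of dimension greater than $\dim D/\fp$ in $E\otimes k(\fp)$. Then some element of $z+E'$ is nonzero in every $E\otimes k(\fp)$.

Take $D=\Lm_0$ and $E=M/\Lm_0Av$. Let $z$ and $E'$ be the images of $Aw_1$ and $A\fb'U$. A prime containing $\fb'$ is maximal, and there $z\ne0$ by (ii). Any other prime $\fp$ does not contain $I$, so $U_\fp$ is a direct summand of corank one in $M_\fp$. The image of $E'$ then has dimension at least $13-2$, which exceeds $\dim\Lm_0=2$. Thus some $w\in w_1+\fb'U$ satisfies (ii) everywhere.
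\end{proof}

\begin{proof}[Proof of theorem \ref{split}]
Take $w$ from proposition \ref{unimod}, and $z$ with $h(w,z)=1$. They span a plane with Gram matrix $H=\left(\begin{smallmatrix}0&1\\1&*\end{smallmatrix}\right)$, which splits off over $\Lm_0$. Its complement $M_0$ is projective of rank $N-2$. It remains to descend from $\Lm_0$ to $\Lm$.

Choose an orthogonal basis of $M_0\otimes L$. The diagonal entries lie in $F$, so they have even order at $t=1$. Rescaling the basis by powers of $1-t$ makes them units at $t=1$. Let $M_1$ be the intersection of $M_0$ with the $\Lm_{(t-1)}$-span of this basis.

Then $M_1$ is a finitely generated reflexive $\Lm$-module. Its localization at $(t-1)$ is the chosen span, and $M_1\otimes\Lm_0=M_0$; see \cite[VII, \S4.3]{Bo}. Since $\Lm$ is regular of dimension two, $M_1$ is projective. It is therefore free \cite{Sw}. Its Gram matrix $A_1$ has entries in $\Lm_0\cap\Lm_{(t-1)}=\Lm$.

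Over $\Lm_0$, the matrix $A$ is congruent to $A_1\oplus H$. So $\det A_1/\det A$ is a unit of both $\Lm_0$ and $\Lm_{(t-1)}$, hence of $\Lm$. As $1-t$ is invertible modulo $\det A$, passing to $\Lm_0$ changes neither the cokernels nor the module $(\det A)^{-1}\Lm/\Lm$ of values of the pairings. The two pairings are thus isometric. Finally, $\sign A(\om)=\sign A_1(\om)$ for $\om\ne1$, and both signatures are constant near $\om=1$.
\end{proof}

\section{The signature function}\label{S5}

Let $K_n$ be chosen uniformly among the rational knots of $n$ crossings, with chiral pairs counted twice. Regard $\sg_K$ as a function of $r=|1-\om|\in[0,2]$, so that $r=2$ gives the ordinary signature. Write $\|\cdot\|$ for the supremum norm, and $C$ for constants.

\begin{theorem}\label{clt}
There is a centered Gaussian process $X$ on $[0,2]$, with continuous paths, such that $\sg_{K_n}/\sqrt n\to X$ in distribution with respect to $\|\cdot\|$. Moreover, $\E\|\sg_{K_n}\|^2\le Cn$. The variable $X(2)$ is standard normal, and the pair $(X(1),X(2))$ is nondegenerate.
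\end{theorem}

Evaluation at $r=2$ recovers the average found in \cite[\S7.1]{St} and the normal law of \cite{Ba}. Cutting the Conway notation into blocks is the method of \cite{BKL,CLMR}. Here we cut at all scales at once. For central limit theorems for a single quasimorphism, see \cite{BH}.

\subsection{Words and runs}

A \emph{word} is a sequence $b=(b_1,\dots,b_k)$ of nonzero integers. It has length $|b|=k$ and reversal $\bar b$. A word of even length describes the rational knot $C(2b_1,-2b_2,2b_3,\dots)$. The words of that knot are exactly $b$ and $\bar b$, and $-b$ describes its mirror image. By \cite[Lemma 3.1]{St} the crossing number is the \emph{cost}
\[
c(b)=2\sum|b_i|-\#\{i:b_ib_{i+1}>0\}.
\]

Let $T_b(r)$ be the tridiagonal matrix with diagonal entries $rb_i$ and neighboring entries $1$. Put $S_b(r)=\sign T_b(r)$. The knot bounds a linear plumbing of bands with $b_i$ full twists. For its Seifert matrix $V$, the matrix $(1-\om)V+(1-\bar\om)V^T$ is congruent to $rT_b(r)$ by a unitary diagonal matrix. So $S_b$ is the signature function, up to a global sign convention. For all words $b,b'$,
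\begin{equation}\label{quasi}
S_b(0)=0,\qquad S_{-b}=-S_b,\qquad S_{\bar b}=S_b,\qquad \|S_{bb'}-S_b-S_{b'}\|\le2 .
\end{equation}
The inequality holds because $T_{bb'}-T_b\oplus T_{b'}$ has just one positive and one negative eigenvalue.

The step function $S_b$ has at most $|b|$ break points, the zeros of $\det T_b$. Its oscillation at any point is at most $2$, since $T_b$ has corank at most one. We work in the separable Banach space $\mathcal B$ that is the closed span of all $S_b$ for $\|\cdot\|$.

A \emph{run} is a nonempty word of constant sign. The cost of a word is the sum of the costs of its maximal runs. Positive runs are counted by cost by the Fibonacci generating function
\[
\frac{z^2}{1-z^2}\cdot\frac1{1-z/(1-z^2)}=\frac{z^2}{1-z-z^2},
\]
which equals $1$ at $z=1/2$. So we may give a run $\rho$ of prescribed sign the probability $2^{-c(\rho)}$. Its cost then has mean $6$ and an exponential tail. Its length is geometric, with mean $3$ and variance $6$.

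A \emph{syllable} is a positive run followed by an independent negative run. Let $Y_1,Y_2,\dots$ be independent syllables, and put $Z_J=S_{Y_1\cdots Y_J}$. For a block $B$ of consecutive syllables, $-\bar B$ has the same law as $B$. Hence $S_B$ is symmetrically distributed.

\subsection{Independent syllables}

\begin{lemma}\label{chain}
Let $f_1,\dots,f_k$ be independent copies of a random step function $f$ on $[0,2]$. Suppose that $f(0)=0$, that $\|f\|\le H$, and that $f$ has at most $d$ break points. Assume that $(f,H,d)$ and $(-f,H,d)$ have the same law. Then, with $\alpha=\E H^2$ and $\beta=\E(dH^2)$,
\[
\E\Bigl\|\sum f_i\Bigr\|^2\le Ck\,\alpha\log(2+\beta/\alpha)\le Ck(\alpha+\beta).
\]
\end{lemma}

\begin{proof}
Insert independent random signs, and condition on the $f_i$. Put $G=\sum H_i^2$ and $D=\sum d_iH_i^2$. The distance $\bigl(\sum(f_i(r)-f_i(r'))^2\bigr)^{1/2}$ has diameter at most $2\sqrt G$.

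Place a mass $H_i^2$ at each break point of $f_i$. At most $4D/\varepsilon^2$ points cut $[0,2]$ into open intervals of mass at most $\varepsilon^2/4$. These points and intervals cover $[0,2]$ by at most $1+8D/\varepsilon^2$ sets of diameter at most $\varepsilon$. Dudley's entropy bound \cite[\S11.1]{LT} now bounds the conditional second moment by
\[
C\Bigl(\int_0^{2\sqrt G}\sqrt{\log(2+8D/\varepsilon^2)}\,d\varepsilon\Bigr)^2\le C'G\log(2+D/G).
\]
The last expression is concave in $(G,D)$, so Jensen's inequality applies.
\end{proof}

\begin{prop}\label{iid}
$Z_J/\sqrt{12J}$ converges in distribution to a centered Gaussian element $X$ of $\mathcal B$, and $\E\max_{j\le J}\|Z_j\|^2\le CJ$.
\end{prop}

\begin{proof}
The blocks of \emph{level} $j$ are $Y_{i2^j+1}\cdots Y_{(i+1)2^j}$, $i\ge0$. At level $0$ put $e_B=S_B$. At higher levels put $e_B=S_B-S_{B'}-S_{B''}$, where $B',B''$ are the halves of $B$. The binary expansion of $J$ and \eqref{quasi} give
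\begin{equation}\label{dyadic}
Z_J=\sum_Be_B+O(\log 2J),
\end{equation}
where the sum is over all such blocks within the first $J$ syllables.

The terms of one level are independent and identically distributed. They are symmetric, since $B\mapsto-\bar B$ negates $e_B$. For $j\ge1$ we have $\|e_B\|\le2$, and $e_B$ has at most $2|B|$ break points. By lemma \ref{chain}, the norm of the sum over level $j$ has second moment at most $CJ(j+1)2^{-j}$. The same holds for $j=0$, with $H=d=|B|$. The square roots of these bounds are summable in $j$, so $\E\|Z_J\|^2\le CJ$.

Fix $\varepsilon>0$. Discard the levels above some $k$, and in the remaining levels discard the blocks of cost above some $k'$. By lemma \ref{chain} and dominated convergence, $k$ and then $k'$ can be chosen so that the discarded sum has $L^2$-norm at most $\varepsilon\sqrt J$ for all $J$. Up to a bounded error, what remains is a sum of $\lfloor J/2^k\rfloor$ independent copies of a centered random vector with finitely many values. Divided by $\sqrt{12J}$, it converges to a Gaussian $X_\varepsilon$.

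As $\varepsilon\to0$, the laws of $X_\varepsilon$ are Cauchy in the Prokhorov metric. Their limit is the law of a centered Gaussian $X$, and $Z_J/\sqrt{12J}\to X$.

Finally, for $j\le J$, the function $Z_J$ is within $2$ of $Z_j+S_{Y_{j+1}\cdots Y_J}$. The second summand is symmetric and independent of $Y_1,\dots,Y_j$. Stopping at the first $j$ with $\|Z_j\|>\lambda+2$ gives L\'evy's inequality
\begin{equation}\label{levy}
\mathbb P\bigl(\max_{j\le J}\|Z_j\|>\lambda+2\bigr)\le2\,\mathbb P\bigl(\|Z_J\|>\lambda\bigr).
\end{equation}
This proves the bound on the maximum.
\end{proof}

\subsection{Fixing the crossing number}

\begin{proof}[Proof of theorem \ref{clt}]
The words of cost $n$ with positive first letter correspond to the compositions of $n$ with even first part, by recording the contribution of each letter to the cost \cite[\S5]{St}. For each parity of the length there are $2^n/12+O(1)$ of them. Only $O(2^{n/2})$ words of cost $n$ satisfy $\bar b=\pm b$. Also $\|S_b\|\le n$, and $X$ is symmetric. So it suffices to consider a uniform word $b$ of even length and cost $n$, with positive first letter.

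Let $\mathcal E_n$ be the event that some initial string of whole runs in $Y_1Y_2\cdots$ has cost $n$ and even length. Each possible string has probability $2^{-n}$. So, conditioned on $\mathcal E_n$, this string has the law of $b$. The count above gives $\mathbb P(\mathcal E_n)\to1/12$. More generally, if $c(Y_1\cdots Y_J)=n-k$ with $k>0$, then
\begin{equation}\label{cond}
\mathbb P(\mathcal E_n\mid Y_1,\dots,Y_J)=\tfrac1{12}+O(2^{-k}).
\end{equation}

The word $b$ consists of whole syllables and possibly one more run. Hence
\[
\|S_b\|\le\max_{j\le n}\|Z_j\|+\max_{j\le n}|Y_j|+2 .
\]
With proposition \ref{iid}, this proves the second moment bound.

Put $J=\lfloor n/12-n^{3/4}\rfloor$ and $J'=\lceil n/12+n^{3/4}\rceil$. With probability tending to $1$, we have $c(Y_1\cdots Y_J)\le n-n^{3/4}$ and $c(Y_1\cdots Y_{J'})>n$. By \eqref{cond}, conditioning on $\mathcal E_n$ changes the law of $(Y_1,\dots,Y_J)$ by $o(1)$ in total variation. When the two inequalities hold,
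\[
\|S_b-Z_J\|\le\max_{J<j\le J'}\|S_{Y_{J+1}\cdots Y_j}\|+\max_{j\le J'}|Y_j|+4 .
\]
The right side is $O(n^{3/8})$ in $L^2$, by proposition \ref{iid} and the exponential tail of $|Y_j|$. Thus $S_b/\sqrt n\to X$. The oscillation of $S_b/\sqrt n$ at any point is at most $2/\sqrt n$, so $X$ has continuous paths.

We have $S_b(2)=\sum\operatorname{sgn}b_i$; see \cite[Lemma 6.1]{St}. So $Z_J(2)$ is a sum of $J$ independent centered terms of variance $12$, and $X(2)$ is standard normal.

Suppose finally that $X(1)=\gamma X(2)$ almost surely for some $\gamma$. Put $\phi(b)=S_b(1)-\gamma S_b(2)$. Evaluate \eqref{dyadic} in the same way, for $J$ divisible by $2^k$. The levels above $k$ contribute at most $C\sqrt{J/2^k}$ in $L^2$, with $C$ independent of $k$, since their terms are bounded and centered. The other levels add up to a sum of $J/2^k$ independent copies of $\phi(Y_1\cdots Y_{2^k})$. The total is $o(\sqrt J)$ in probability. So the central limit theorem forces $\E\,\phi(Y_1\cdots Y_{2^k})^2\le C^2$ for all $k$.

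The argument for \eqref{levy}, applied to $\phi$, then shows that $\sup_j|\phi(Y_1\cdots Y_j)|$ is almost surely finite. By \eqref{quasi}, so is $\sup_j|\phi(Y_j)|$. Every syllable occurs almost surely, so $\phi$ is bounded on syllables.

However, for the constant word $(a,\dots,a)$ of length $l$, the eigenvalues of $T(1)$ are $a+2\cos\frac{\pi i}{l+1}$. Therefore
\[
\phi(1,\dots,1,-1)=(\tfrac13-\gamma)l+O(1),\qquad
\phi(2,\dots,2,-1)=(1-\gamma)l+O(1).
\]
These cannot both be bounded.
\end{proof}

\section{Further applications}\label{S6}

\subsection{Distribution of slice genus and algebraic unknotting number}

\begin{theorem}\label{dist}
For rational knots of $n$ crossings, as $n\to\infty$, the variables $\gt/\sqrt n$ and $\gz/\sqrt n$ converge in distribution to $\|X\|/2$. The variable $u_a/\sqrt n$ converges in distribution to $(\max X-\min X)/2$. The averages satisfy
\[
\E\,\gt(K_n)\sim\E\,\gz(K_n)\sim\kappa\sqrt n,\qquad \E\,u_a(K_n)\sim\kappa'\sqrt n,
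\]
where $\kappa=\E\|X\|/2$, $\kappa'=\E\max X$, and
\[
\frac1{\sqrt{2\pi}}<\kappa\le\kappa'\le2\kappa<\infty .
\]
The proportion of these knots with $\gz=\tilde\sg/2$ tends to $1$. All this holds also when chiral pairs are counted once.
\end{theorem}

\begin{proof}
For rational knots $m\le1$ and $\eta_K\le1$. By theorem \ref{main} and corollary \ref{cyc}, both $\gt$ and $\gz$ equal $\|\sg_K\|/2+O(1)$, and
\[
u_a=\tfrac12(\max\sg_K-\min\sg_K)+O(1),
\]
with absolute constants. Theorem \ref{clt} gives the limit laws, and its second moment bound gives convergence of the means. The formula for $\kappa'$ uses the symmetry of $X$. Since $X(0)=0$, we have $\kappa\le\kappa'\le2\kappa$.

As $(X(1),X(2))$ is nondegenerate, $|X(1)|>|X(2)|$ with positive probability. Hence $2\kappa>\E|X(2)|=\sqrt{2/\pi}$. Also $\tilde\sg\ge|\sg_K(-1)|\ge14$ with probability tending to $1$, and then corollary \ref{cyc} gives $\gz=\tilde\sg/2$.

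The invariants do not change under mirroring, and achiral knots form an exponentially small proportion. This gives the last assertion.
\end{proof}

\begin{rem}
For the smooth slice genus and the ordinary unknotting number, the theorem gives only the lower bounds $(\kappa-o(1))\sqrt n$ and $(\kappa'-o(1))\sqrt n$ on the averages. Their orders of growth remain open. We also do not know closed formulas for $\kappa$ and $\kappa'$.
\end{rem}

\subsection{Torus knots}

\begin{theorem}
For every torus knot, $\gt=\hat\sg/2$.
\end{theorem}

\begin{proof}
Consider $T(p,q)$ with $2\le p<q$. For $p=2$ the signature bound equals the genus. The case $p=3$ is proved in \cite{BBL}. The knot $T(4,5)$ has $\hat\sg=10$ and genus $6$, and $\gt\le5$ by \cite{BFLL}.

Torus knots have cyclic Alexander module, and $\Delta$ has only simple roots. By corollary \ref{cyc} it thus suffices to show $\hat\sg\ge14$ in the remaining cases. The mean of $\sg_K$ over $S^1$ has absolute value $(p-1/p)(q-1/q)/3$; see \cite{KM}. For $p\ge4$ this exceeds $12$, except for $T(4,5)$, $T(4,7)$, $T(4,9)$, $T(5,6)$ and $T(5,7)$. Brieskorn's formula \cite{Br}
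\[
|\sg_K(-1)|=(p-1)(q-1)-4\,\#\{i,j\ge1:\ i/p+j/q<1/2\}
\]
gives $14$, $16$, $16$ and $16$ for the last four.
\end{proof}

\begin{rem}
The equality $\gt=\hat\sg/2$ does not extend to all knots of large signature. Yanagida \cite{Ya} found positive 3-braid knots with $\gt=\hat\sg/2+1$ and $\hat\sg$ arbitrarily large. For a rational knot with $\hat\sg\ge14$, our results leave $\gt$ undecided only if $\tilde\sg=\hat\sg+2$, which requires a multiple root of $\Delta$ on $S^1$. We do not claim that the constants $12$ and $14$ in theorem \ref{main} are optimal.
\end{rem}

\end{document}
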